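# Irreducibility of spaces of rational curves on general blow-ups of the plane

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be the blow-up of the complex projective plane at $r$ very general points, let $H$ be the class of a line, and let $E_1,\dots,E_r$ be the exceptional classes. For $\beta=dH-\sum m_iE_i$ put
$$\deg\beta=d,\qquad \kappa(\beta)=-K_X\cdot\beta=3d-\sum m_i .$$
The Kontsevich space $\overline M_{0,n}(X,\beta)$ contains the open set $M^{\rm bir}_{0,n}(X,\beta)$ of maps from $\mathbb P^1$ which are birational onto their images. This set has pure dimension $\kappa(\beta)-1+n$ (see [GP]). In general the Kontsevich space has further components, coming from multiple covers.

We will prove that **there is a constant $k(r)$ such that $M^{\rm bir}_{0,n}(X,\beta)$ is irreducible or empty whenever $\kappa(\beta)\ge k(r)$.** No bound is placed on the degree or the multiplicities. It follows that the rational plane curves of degree $d$ with ordinary points of multiplicities $m_1,\dots,m_r$, and otherwise only nodes, form an irreducible or empty family when $\sum m_i\le 3d-k(r)$. We do not settle the classes with $\kappa(\beta)<k(r)$, nor whether the constant can be taken independent of $r$.

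For homogeneous spaces irreducibility is due to Thomsen [Th] and Kim–Pandharipande [KP]. Testa [Te] proved it for $r\le8$. Kim, Lee and Oh [KLO] treated blow-ups under numerical conditions on the class. From [Te], [HRS] and [LT] we take the methods of breaking free curves, sliding their components, and gluing families with irreducible evaluation fibres.

For $r\ge9$ these methods meet a new difficulty: a curve with $\kappa=1$ cannot be broken, but its degree can be arbitrarily large. We break such curves by moving the blown-up points along a cubic, a specialization also used in [GP]. An intersection computation gives a quartic identity for the classes that split off. A lattice argument then shows that one of these classes can be passed to a neighbouring curve. When the class has square $-2$, the degeneration is the one studied in [AB] and [Va].

## 2. Summary on $\overline M_{0,0}(X,\beta)$

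We assume $r\ge9$. Constants depend only on $r$ unless we say otherwise.

### 2.1. The surfaces

Fix a very general plane cubic $E$, with a flex as origin, and put $A=E^r$. Blowing up successively points $p_1,\dots,p_r$ of $E$ gives a smooth projective family $\mathcal X\to A$. On each fibre $E$ is anticanonical, so an irreducible rational curve has $\kappa\ge0$. We call it *rigid* if $\kappa=1$ and *null* if $\kappa=0$. The class of a null curve is trivial on $E$, that is, $\sum m_ip_i=0$.

Until the proof of Theorem 1, $X$ denotes the fibre over a point of $A$ which is generic over the field of definition of $E$. Thus $X$ has no null curves. By adjunction, its rational curves of negative square are $(-1)$-curves.

### 2.2. Families

A stable map is *free* if the pull-back of the tangent bundle is globally generated on each component. We use the following facts on all fibres of $\mathcal X$ (see [Ko, II], [FP]).

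* **(D1)** Free maps are unobstructed, their nodes can be smoothed independently, and evaluation at one marked point is smooth at them. Only finitely many irreducible rational curves of a given degree are not free.
* **(D2)** Irreducible rational curves with $\kappa=k\ge1$ depend on $k-1$ parameters, and null curves do not move. So cycles of rational curves with $\kappa=k$ and at least $s$ non-null components, counted with multiplicity, depend on at most $k-s$ parameters.
* **(D3)** Every component of $\overline M_{0,0}$ has dimension at least $\kappa-1$. The persistence of a given node is locally one equation.

A *family* $\mathcal F$ is an irreducible component of some $\overline M_{0,0}(X,\gamma)$ containing a free map. We write $[\mathcal F]=\gamma$, and call $\deg\gamma/\kappa(\gamma)$ its *slope*. The family is *birational* if its general member is birational onto its image.

A birational family is *very free* if $\kappa\ge3$, and a *piece* if $\kappa\in\{2,3\}$. A *ruling* is the family of fibres of a conic bundle. Its reducible fibres are pairs of $(-1)$-curves. By (D1) and (D3), for $\kappa(\beta)\geq2$ the components of $M^{\rm bir}_{0,0}(X,\beta)$ correspond to the birational families of class $\beta$.

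### 2.3. Special cases

By [Th] there is just one family of class $nH$. For $n=1$ we call it $\mathcal L$.

**Lemma 1.** *There is at most one very free family of class $\beta$ if $m_i=0$ for all $i\ge9$, or if $\kappa(\beta)\ge2(d-m_1)$.*

**Proof.** The first case is Testa's theorem: on a general del Pezzo surface of degree one, $M^{\rm bir}_{0,0}$ is irreducible or empty in every class other than $-K$ [Te].

In the second case let $\varphi:X\to\mathbb P^1$ be given by $|H-E_1|$, and put $a=d-m_1$. A general member $f$ of the family misses the critical points of $\varphi$, and $f^*T_\varphi$ has degree $\kappa(\beta)-2a\ge0$. Hence $g=\varphi f$ is a general rational function of degree $a$.

For $j\ge2$ record the subset $S_j=f^{-1}(E_j)$ of the fibre $g^{-1}(\varphi(E_j))$. The space of data $(g,S_2,\dots,S_r)$ is irreducible. Indeed, the monodromy on each fibre is the full symmetric group, and a loop around the locus of $g$ branched over $\varphi(E_j)$ is a transposition in that fibre and trivial in the others.

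For given data the plane map is $(hg_0:hg_1:u)$, and the conditions at the $S_j$ are linear in the forms $h,u$. So only one component can dominate the space of data. $\square$

## 3. Reduced classes

The Weyl group is generated by the reflections in $\alpha_0=H-E_1-E_2-E_3$ and $\alpha_i=E_i-E_{i+1}$. A *marking* is an image $(H',E_i')$ of $(H,E_i)$ under this group. It comes from a sequence of quadratic transformations, and presents $X$ again as a generic fibre as in 2.1.

A class is *reduced* if $m_1\ge\dots\ge m_r\ge0$ and $d\ge m_1+m_2+m_3$. Every nef class is reduced in some marking. The reduced classes are the sums $\beta=\sum n_i\omega_i$ with $n_i\ge0$, where
$$\omega_0=H,\quad \omega_1=H-E_1,\quad \omega_2=2H-E_1-E_2,\quad \omega_i=3H-E_1-\dots-E_i\ \ (i\ge3).$$
If $\omega$ is reduced and $w$ is in the Weyl group, then $w\omega-\omega$ is a non-negative combination of the $\alpha_i$ [Ka, 3.12]. Hence
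$$\beta\cdot w\omega\ge\beta\cdot\omega\qquad(\beta,\omega\text{ reduced}).\tag{1}$$

A rational curve $R$ of positive degree has $\omega_i\cdot R\ge\kappa(R)\geq1$ for $i\ge3$. So a reduced class satisfies
$$\beta\cdot R\ge m_3.\tag{2}$$

In the next three lemmas $\beta$ is reduced of degree $d$, with $\kappa(\beta)>0$. Put $\nu(\beta)=n_0+\dots+n_8$, and let $\|\cdot\|$ be the Euclidean norm of the coordinates. Since $\kappa(\omega_i)\le6$ for $i\le8$, and $\kappa(\omega_i)=9-i$ for $i\geq 3$, we have
$$\kappa(\beta)\le6\nu(\beta),\qquad \|\beta-n_9\omega_9\|=O(\nu(\beta)).\tag{3}$$

**Lemma 2.** *If $\omega_i\cdot\delta\ge0$ for all $i$, and $\omega_i\cdot\delta\ge1$ for $i\le9$, then $\beta\cdot\delta\ge d/30$.*

**Proof.** The class $\sum_{i\le9}n_i\omega_i$ has degree $d-3m_{10}\ge d/10$, where $m_{10}=0$ if $r=9$. So $\sum_{i\le9}n_i\ge d/30$. $\square$

**Lemma 3.** *There are $c,C>0$ with the following property. If $\|\xi\|\le c\,\nu(\beta)$, then every marking in which $\beta+\xi$ is reduced has $H\cdot H'\le C$.*

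**Proof.** Write $H'=eH-\sum\mu_jE_j$. From $\sum\mu_j=3e-3$ and $\mu_j\le e-\mu_1$ for $j\ge2$, we get $\omega_1\cdot H'\ge2(e-1)/(r-2)$. The other $\omega_i$ with $i\le8$ are big. So there is $c'>0$ with $\omega_i\cdot(H'-H)\ge c'e$ for all $i\le8$, once $e$ is large.

By (1), $\omega_i\cdot(H'-H)\ge0$ for all $i$. Thus $(\beta+\xi)\cdot(H'-H)>0$ if $c$ is small and $e$ is large. This contradicts (1) in the new marking. $\square$

When $H\cdot H'\le C$, an irreducible curve of bounded degree in one marking has bounded degree in the other.

**Lemma 4.** *There is $\varepsilon>0$ with the following property. Suppose $\beta\cdot\omega_1\ge d/r$. Then $\beta^2\ge\kappa(\beta)d/(6r)$. Moreover, let $\gamma$ be reduced, with $\kappa(\gamma)>0$ and $\beta\cdot\gamma\le\varepsilon\beta^2$. Then*
$$\beta-\gamma=(\beta-t\omega_9)+\xi$$
*for some $t$, where $\beta-t\omega_9$ is reduced and $\|\xi\|\le c\,\nu(\beta)/2$.*

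**Proof.** We have $\beta\cdot\omega_i\ge d/r$ for $i\le8$, while $\beta\cdot\omega_9\ge\nu(\beta)$ and all $\beta\cdot\omega_i$ are positive. Hence
$$\beta\cdot\gamma\ge\nu(\gamma)d/r+n_9(\gamma)\nu(\beta).$$
Taking $\gamma=\beta$ gives the first claim.

By (3) and $\omega_9^2=0$ we have $\beta^2=O(\nu(\beta)d)$. So the hypothesis on $\gamma$ gives $\nu(\gamma)=O(\varepsilon\nu(\beta))$ and $n_9(\gamma)=O(\varepsilon(n_9(\beta)+\nu(\beta)))$. Take $t=\min(n_9(\gamma),n_9(\beta))$ and apply (3) to $\gamma$. $\square$

## 4. Boundary of $\overline M_{0,0}(X,\beta)$

### 4.1. Products

The following argument is in the spirit of [LT].

**Lemma 5.** *The evaluation map from the universal curve of a very free family has irreducible general fibre.*

**Proof.** Normalize $X$ in the algebraic closure of $\mathbb C(X)$ in the function field of the universal curve, and let $g:Y\to X$ be the minimal resolution. Write $K_Y=g^*K_X+N$. Evaluation is smooth at free curves, so a general member lifts to a curve $C\subset Y$ disjoint from $N$.

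We have $K_Y\cdot C<0$ and $C^2>0$. By the Hodge index theorem $q(Y)=0$ and the support of $N$ is negative definite. If $N\ne0$, choose a component $Z$ of $N$ with $N\cdot Z<0$. Since $(K_Y+Z)\cdot C<0$, we have $h^0(K_Y+Z)=0$, so $Z$ is smooth and rational.

If $g$ contracts $Z$, then $K_Y\cdot Z<0$, contrary to minimality. Otherwise $K_Y\cdot Z\le-2$, because $X$ has no null curves, and this contradicts $Z^2<0$. So $g$ is étale, hence an isomorphism. $\square$

Let $\mathcal H$ be very free and let $\mathcal F$ be any family. By Lemma 5 and (D1), the gluings of a free member of $\mathcal H$ to a free member of $\mathcal F$ at one point form an irreducible space. They therefore lie in a single family $\mathcal H\mathcal F$. It is very free, since some member has a component of multiplicity one.

We can attach several curves to the same member of $\mathcal H$. So a product is defined, and independent of the order, as soon as one factor is very free. If $\mathcal G$ contains a gluing of free members of $\mathcal F$ and $\mathcal F'$, then $\mathcal H\mathcal G=\mathcal H\mathcal F\mathcal F'$. We call $\mathcal F$ a *factor* of $\mathcal K$ if $\mathcal K=\mathcal H\mathcal F$ with $\mathcal H$ very free.

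Two pieces with $\kappa=2$ have a gluing in a very free family, unless they are the same ruling. Indeed, it suffices to glue two distinct curves through a general point. If there are none, the pieces coincide and their evaluation map is birational. Distinct free members are then disjoint by (D1).

### 4.2. Breaking

**Lemma 6.** *Let $\mathcal G$ be very free of class $\gamma$. In each case below, $\mathcal G$ contains a curve $C\cup C'$ with the stated property, where $C,C'$ are irreducible and birational, $C$ is free, and $C'$ is free or rigid.*

* *(a) If $\kappa(\gamma)\ge4$: the curve $C'$ is free.*
* *(b) If $\gamma$ has slope $\rho>1/3$: the curve $C$ has slope less than $\rho$.*
* *(c) If $F$ is the class of a ruling and $F\cdot\gamma\ge2$: both $F\cdot C$ and $F\cdot C'$ are positive.*

**Proof.** Put $k=\kappa(\gamma)$. Take a complete one-parameter family $S\to B$ of members through $k-2$ general points. It has a dominant map $f:S\to X$ and $k-2$ contracted sections. By (D2), a reducible member has exactly two components. They are birational, and a component with $\kappa=k'$ contains exactly $k'-1$ of the points. Fix a contracted section $\sigma$, and write the reducible fibres as $C_b\cup C_b'$ with $\sigma$ meeting $C_b$.

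(a) Let $\sigma'$ be a second contracted section. If no fibre separates $\sigma$ from $\sigma'$, then $(\sigma-\sigma')^2=0$. But they are disjoint curves of negative square.

(b) Put $\alpha=H+\rho K_X$. Then $f^*\alpha$ has degree zero on the fibres and on $\sigma$. So $f^*\alpha\equiv-\sum n_b(\alpha\cdot C_b')C_b'$, where $n_b=-1/(C_b')^2>0$ is computed on $S$. Intersecting with $f^*H$ gives
$$\deg f\cdot(1-3\rho)=-\sum n_b(\alpha\cdot C_b')\deg C_b' .$$
Hence $\alpha\cdot C_b'>0$ for some $b$, and then $\alpha\cdot C_b<0$.

(c) Let $\varphi$ be the conic bundle and $a=F\cdot\gamma$. If the claim fails, composition with $\varphi$ maps $B$ to the space of rational functions of degree $a$ modulo reparametrization. This space is affine, so the map is constant. The variation of a general member is then a non-zero section of $f^*T_\varphi$ vanishing at $k-2$ points. This bundle has degree $k-2a<k-2$, a contradiction. $\square$

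By (a), every very free family is a product of pieces and one very free family with $\kappa\le4$. Likewise every birational factor can be split into pieces.

### 4.3. Tails

A rigid curve $R$ is a *tail* of a family $\mathcal N$, with *body* $\mathcal F$, if $\mathcal N$ contains a gluing $C\cup R$ with $C$ an irreducible free birational member of $\mathcal F$. Such gluings form a smooth space of dimension $\kappa(\mathcal N)-2$, which is smooth over the normalization of $R$. By (D3), $\mathcal N$ contains a whole component of this space.

**Lemma 7.**

* *(a) Let $R$ be a tail of $\mathcal N$ with body $\mathcal F$. Let $C'\cup R$ be any gluing of $R$ to an irreducible free birational member of a family $\mathcal P$. If $\mathcal P$ or $\mathcal N$ is very free, then $\mathcal P\mathcal N=\mathcal P'\mathcal F$ for a very free family $\mathcal P'$ containing $C'\cup R$.*
* *(b) A very free family with $\kappa\ge5$ has tails in at least $r-1$ classes.*

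**Proof.** Suppose that a family contains a chain of three distinct birational curves, and fix one node. By (D2) and (D3), the chain deforms in the family so that this node persists and its two sides become irreducible, each free or rigid.

(a) Move the two gluings so that they use distinct general points of $R$. The chain $C\cup R\cup C'$ lies in $\mathcal P\mathcal N$, because evaluation is smooth at $C'$. Keep the node on $C$.

(b) Write the family as $\mathcal H\mathcal F$ with $\mathcal F$ a piece. Take $f:S\to X$ in $\mathcal F$ as in Lemma 6, using all of $\mathcal F$ if $\kappa(\mathcal F)=2$. A class $\alpha$ orthogonal to all fibre components has $(f^*\alpha)^2=0$, hence $\alpha^2=0$. So these components span a space of dimension at least $r$.

There are therefore $r-1$ members $C_1\cup C_2$, each with two distinct components, which give independent classes modulo $[\mathcal F]$. Number the components so that $C_2$ is rigid and $[\mathcal H]\cdot C_1>0$. Attach a member of $\mathcal H$ to $C_1$ and keep the node on $C_2$. $\square$

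In case (a) we say that $R$ is *moved to* $\mathcal P$. This is possible whenever $[\mathcal P]\cdot R>0$.

**Lemma 8.** *Let $e+e'$ be a reducible fibre of a ruling $\mathcal F$. Let $\mathcal H$ be very free and $\mathcal G$ birational, with $[\mathcal H]\cdot e>0$ and $[\mathcal G]\cdot e'>0$. Then $\mathcal H\mathcal F\mathcal G=\mathcal H'\mathcal G'$, where $\mathcal H',\mathcal G'$ are very free of classes $[\mathcal H]+e$ and $[\mathcal G]+e'$.*

**Proof.** Attach general members of $\mathcal H$ and $\mathcal G$ to $e$ and $e'$. We have $H^1(T_X|_{e\cup e'})=0$, and attaching free curves preserves this vanishing. So the chain is unobstructed. Smooth either its middle node or its two outer nodes. $\square$

**Lemma 9.** *Let $\mathcal K$ be very free, with $\kappa(\mathcal K)\ge4n-1$ and $F\cdot[\mathcal K]\ge n$ for every ruling $F$. Then $\mathcal K$ is a product of birational families, at least $n$ of which are very free with $\kappa\le4$.*

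**Proof.** Write $\mathcal K$ as a product of $h$ very free families with $\kappa\le4$ and some pieces with $\kappa=2$, with $h$ maximal. Suppose $h<n$. Then there are at least two pieces with $\kappa=2$, and by maximality they are all the same ruling $F$.

One of the very free factors has $F$-degree at least two. Break it by Lemma 6(c), and join one copy of the ruling to each side, using Lemma 7(a) if that side is rigid. This gives two very free families. Splitting them further, we increase $h$. $\square$

## 5. Walls

A *wall* is a component of a divisor $\{\sum m_ip_i=0\}\subset A$, defined by a non-zero class with $\kappa=0$. At a very general point of a wall, the classes trivial on $E$ form a group $\mathbb Z\delta$. We only consider walls carrying null curves, and choose the *class* $\delta$ of the wall so that these are positive multiples of $\delta$. Either $\delta^2\ge0$, or $\delta$ is the class of a $(-2)$-curve.

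A *degeneration* to the wall is a pointed smooth curve $(\Delta,0)\to A$, with $0$ mapping to a very general point of the wall, together with an identification of $X$ with the geometric generic fibre. The identification is made by an isomorphism of ground fields and respects the marking. We make finite base changes freely.

A curve *breaks* if its stable limit has a null component and exactly one non-null component, counted with multiplicity. For a rigid curve the last condition is automatic.

Let $W$ be the real span of $E_1,\dots,E_r$. On $W$ we have $\|\alpha\|^2=-\alpha^2$.

**Proposition 1.** *Let $R$ be rigid, of class $\gamma$ and degree $d\geq1$. There are finitely many numbers $w_\delta>0$, indexed by classes of walls on which $R$ breaks, such that*
$$\sum_\delta w_\delta(x\cdot\delta)^2(\alpha\cdot\delta)^2=\|\alpha\|^2(x\cdot\gamma)^2+O\big(d\,\|x\|^2\|\alpha\|^2\big)\tag{4}$$
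*for all $x,\alpha\in W$ with $\alpha\cdot\gamma=0$.*

**Proof.** We may assume that $\alpha$ and $x=\sum x_iE_i\neq 0$ are integral. Map $B=E$ to $A$ by $t\mapsto(p_i+x_it)_i$, with $p$ very general. Over a finite cover of $B$, each conjugate of $R$ over the function field of $A$ extends to a family of stable maps $f:S\to\mathcal X_B$. We divide all intersection numbers by the degree of this cover, and average over the conjugates.

Each node of a fibre of $S$ cuts off a tree of null curves, of some class $m\delta$. Let $\ell$ be the order of vanishing of its smoothing parameter. Since $f^*\alpha$ has degree zero on the fibres,
$$(f^*\alpha)^2=-\sum_{\rm nodes}\ell\,m^2(\alpha\cdot\delta)^2 .$$
The curve $B$ meets a wall $Z$ of class $\delta$ transversally in $c_Z(x\cdot\delta)^2$ general points, with $c_Z$ independent of $x$. The average of $\sum\ell m^2$ at such a point depends only on $Z$. So the average of $-(f^*\alpha)^2$ has the form of the left side of (4).

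Numerically, $f_*S$ is $\gamma$ plus $N$ times a fibre of $\mathcal X_B\to B$. Restrict it to $E\times B$. There $f_*S$ becomes the graph of $-\sum m_i(p_i+x_it)$, the class $H$ becomes three times the zero section, and $E_i$ becomes the graph of $p_i+x_it$. Intersecting with the zero section gives
$$N=(x\cdot\gamma)^2+\sum m_ix_i^2 .$$
Thus $-(f^*\alpha)^2=N\|\alpha\|^2-(\alpha\cdot\alpha\cdot\gamma)_{\mathcal X_B}$. The last term is the degree on $B$ of a divisor class on $A$, trilinear in $\alpha,\alpha,\gamma$. It is quadratic in $x$, so it is $O(d\|x\|^2\|\alpha\|^2)$. $\square$

**Definition 1.** A wall class $\delta$ is *open* for a class $b$ if $(b-j\delta)\cdot\delta>j$ for every integer $j\ge0$ such that $b-j\delta$ is nef.

If $\delta^2=-2$, this holds as soon as $b\cdot\delta>0$.

**Proposition 2.** *There is a constant $B_0$ with the following property. Let $b$ be nef and reduced, with $b^2>0$ and $\kappa(b)\ge180$. Let $R$ be rigid, of class $\gamma$ and degree $d>B_0$, and let $\xi_1,\dots,\xi_{r-9}$ be any classes. Then $R$ breaks on a wall whose class $\delta$ is open for $b$, satisfies $b\cdot\delta\ge2$, and is not in the span of $\gamma$ and the $\xi_i$.*

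**Proof.** Decompose $W=W_1\oplus W_2\oplus U$ orthogonally, where $W_1$ is spanned by the projection of $b$, and $W_1\oplus W_2$ by the projections of $b$ and $\gamma$. Let $p(\delta)$ be the norm of the projection of $\delta$ to $U$.

Summing (4) over $x,\alpha$ in an orthonormal basis of $U$ gives
$$\sum w_\delta\,p(\delta)^4=O(d).$$
Taking instead $x=\sum E_i$, for which $x\cdot\delta=3\deg\delta$, gives
$$\sum w_\delta(\deg\delta)^2(\alpha\cdot\delta)^2\ge d^2/2$$
for every unit vector $\alpha\in U$, if $d$ is large.

Call a class $\delta$ in these sums *narrow* if $\deg\delta>0$ and $p(\delta)\le C_1\deg\delta/\sqrt d$. If $C_1$ is large, the first estimate shows that the other classes contribute at most $d^2/4$ to the second sum. Hence no non-zero vector of $U$ is orthogonal to all narrow classes.

Call a narrow class *bad* if it is not open for $b$, or if $b\cdot\delta<2$. We claim that the bad classes span a space of dimension at most six. This suffices. Indeed $\dim U\ge r-2$, so some non-zero $\alpha\in U$ is orthogonal to the bad classes and to the $\xi_i$. Any narrow $\delta$ with $\alpha\cdot\delta\ne0$ then has the required properties.

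We first show that, after rescaling a bad class to another integral class of degree $e\le d$,
$$\text{its projection to }W_2\oplus U\text{ has norm }O(e^{-1/2}).\tag{5}$$
This is clear for classes of bounded degree.

Suppose that $\delta\cdot E_l=0$ for all $l\ge10$. If $\delta^2\ge0$, then $\delta$ is a multiple of $\omega_9$, and we replace it by $\omega_9$. Otherwise $\delta=\delta_0+n\omega_9$, with $\delta_0$ a root of the finite system $E_8$. Since $\delta_0+\omega_9$ is a positive root, $b\cdot\delta\ge(n-1)\kappa(b)$ for $n\geq1$. So such a bad class has bounded degree.

In the remaining case we may assume $e=\deg\delta\ge2$. Lemma 2 then gives $b\cdot\delta\ge\deg b/30\ge2$. Since $\delta$ is bad, $u=\delta^2\ge0$, and $b-j\delta$ is nef for some $j\ge j_0=b\cdot\delta/(1+u)$. It follows that
$$j(1+u)\ge\deg b/30\ge je/30 .$$
The class $b-j_0\delta$ is also nef. The inequality $(b-j_0\delta)^2\ge0$ can be rewritten as
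$$\frac{(b\cdot\delta)^2}{b^2}-\delta^2\le\frac1{2+u}\le\frac{30}e .$$
The left side is the squared norm of the projection of $\delta$ to the negative definite space $b^\perp$, which contains $W_2\oplus U$. This proves (5).

Narrowness is unchanged by rescaling. Together with (5) it gives $p(\delta)=O(q)$, where $q=\min(e^{-1/2},d^{-1/6})$.

Suppose that there are seven independent bad classes, of degrees $e_1\le\dots\le e_7\le d$. Their projections to $W$ are independent lattice vectors, since $\kappa(\delta)=0$. Their components in $W_1,W_2,U$ have sizes $O(e_i)$, $O(e_i^{-1/2})$ and $O(q_i)$. The wedge product of the first $n$ has norm at least one. In each term of its expansion, $W_1$ and $W_2$ occur at most once. Since $e_i/q_i\le e_n/q_n$ and $e_i^{-1/2}/q_i\le1/q_1$, we obtain
$$1=O(e_nq_2q_3\cdots q_{n-1}).$$
Up to constant factors, this gives successively $e_5\ge d^{1/2}$, $e_6\ge d^{3/4}$ and $e_7\ge d^{9/8}$. This is impossible for large $d$. $\square$

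The next proposition explains the role of openness.

**Proposition 3.** *Let $\mathcal H$ be very free of class $b$. Let $G$ be an irreducible birational curve of class $\gamma$, free or rigid, which breaks on a wall whose class $\delta$ is open for $b$. Then there is a gluing $C\cup G$, with $C\in\mathcal H$ irreducible, free and birational, which has the following property.*

*Every family $\mathcal N$ containing $C\cup G$ also contains a curve $C'\cup G'$ of classes $b+m\delta$ and $\gamma-m\delta$, for some $m\ge1$. Both components are irreducible and birational, $C'$ is free, and $G'$ is free or rigid. If $\delta^2=-2$, then $m=1$.*

**Proof.** We begin with the choice of $C$. The limit of $\mathcal H$ has a component which is generically finite over the Chow variety. By (D2), its general member consists of a general free curve $C_0$ of some class $b-j\delta$, with at most $j$ trees of null curves attached.

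Let $D$ be a null curve in the limit of $G$. The curve $C_0$ meets $D$ transversally, at more than $j$ general points of $D$. So one of these points, $y$, carries no tree. Choose a point of $G$ which specializes to a point over $y$ on a null component.

In the total space of $\mathcal H$ over $\Delta$, with one marked point, passing through this section is two equations. The solution set has dimension at least $\kappa(b)-1$ at our pointed curve, while its special fibre has dimension $\kappa(b)-2$ there. So our pointed curve is the limit of some $C\in\mathcal H$ through the chosen point of $G$. This $C$ is irreducible and birational, and it is free because $C_0$ is general.

Let $w$ be the limit of $C\cup G$. Its non-null components are $C_0$ and a curve $G_0$.

Now let $\overline{\mathcal N}$ be the normalized closure of $\mathcal N$ over $\Delta$. Let $\pi:\overline{\mathcal N}\to N$ be the birational morphism to the normalization of its image in the relative Chow variety. Choose a point above $w$, and let $\Phi$ be the connected fibre of $\pi$ through it. We work over a small neighbourhood of $\pi(\Phi)$.

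The curves $C_0$ and $G_0$ occur with multiplicity one in the cycle. Transversals at general points of them therefore define sections $\sigma,\sigma'$ of the universal curve. A node separating these sections has a class $\gamma-m\delta$ on the side of $\sigma'$, for some $m\in\mathbb Z$. Let $D_m$ be the divisor defined by the smoothing parameters of the nodes with this value of $m$.

For a divisor class $\alpha$, the relation of Lee and Pandharipande [LP] reads
$$\sum_m\alpha\cdot(\gamma-m\delta)\,D_m\ \sim\ {\rm ev}_\sigma^*\alpha-{\rm ev}_{\sigma'}^*\alpha+\alpha\cdot(b+\gamma)\,\psi_\sigma .$$
On our neighbourhood the right side is trivial. The evaluation maps have small image, and the equation of the transversal trivializes the cotangent line $\psi_\sigma$. Choose $\alpha$ with $\alpha\cdot\gamma=0$ and $\alpha\cdot\delta\ne0$. We find that a positive multiple of $\sum mD_m$ is the divisor of a meromorphic function $\phi$.

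At $w$ all separating nodes have $m\ge0$, and at least one has $m>0$. So $1/\phi$ is not holomorphic. As $N$ is normal, $\phi$ must vanish along a divisor which meets $\Phi$ and is not contracted by $\pi$. This divisor lies in some $D_m$ with $m\ge1$.

By (D2) it cannot lie over $0\in\Delta$, since its cycles have two non-null components. It therefore gives a family of cycles on $X$ of dimension $\kappa(b+\gamma)-2$. By (D2) again, its general member is a curve $C'\cup G'$ as required.

Finally suppose $\delta^2=-2$. The class of the subtree attached at each point of $C_0$ is constant on $\Phi$. So $C'$ can be specialized to a curve with a tree of degree $m$ over $D$ attached at the transversal point $y$.

Let $\Lambda$ be a small disc transversal to $D$ at another point. The divisor $D+\Lambda$ has degree $-1$ on $D$. Its line bundle has no $H^1$ on a tubular neighbourhood of $D$, so the divisor deforms with the surface. The part of $C'$ which specializes to the tree and a small disc around $y$ has intersection number $1-m$ with the deformed divisor. Hence $m=1$. $\square$

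## 6. Properties of the components of $\overline M_{0,0}(X,\beta)$

We show in three steps that a family with large $\kappa$ has lines as factors.

**Proposition 4.** *There is a constant $B_1$ with the following property. Let $\mathcal K=\mathcal N\mathcal G$, with $\mathcal N,\mathcal G$ very free and $\kappa(\mathcal N)$ sufficiently large. Suppose that at most $r-9$ classes of rigid curves are orthogonal to $[\mathcal G]$. Then $\mathcal K=\mathcal H\mathcal G'$, where $\mathcal H,\mathcal G'$ are very free and $[\mathcal G']=[\mathcal G]+R$. Here $R$ is rigid, and has degree at most $B_1$ in any marking in which $[\mathcal N]$ is reduced.*

**Proof.** Consider all decompositions $\mathcal K=\mathcal H\mathcal G'$ into very free families in which $\mathcal G'$ has a tail $R$ with body $\mathcal G$. They exist by Lemma 7. Choose one for which $b=[\mathcal H]$ has maximal square, and take a marking in which $b$ is reduced.

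Suppose $\deg R>B_0$. Apply Proposition 2, including among the $\xi_i$ all rigid classes orthogonal to $[\mathcal G]$. Let $C\cup R$ be the gluing given by Proposition 3. By Lemma 7(a), $\mathcal K=\mathcal N'\mathcal G$ for a family $\mathcal N'$ containing $C\cup R$.

Thus $\mathcal N'$ has a tail of class $R-m\delta$, with a body of class $b+m\delta$. The tail is none of the $\xi_i$, so it can be moved to $\mathcal G$. But $b\cdot\delta\ge2$, and $m=1$ if $\delta^2=-2$. Hence $(b+m\delta)^2>b^2$, a contradiction.

So $\deg R\le B_0$. Since $[\mathcal N]=b+R$, the claim follows from (3) and Lemma 3. $\square$

**Proposition 5.** *There is a constant $B_2$ with the following property. Let $\beta$ be reduced, with $\beta\cdot\omega_1\ge\deg\beta/r$ and $\kappa(\beta)$ sufficiently large. Then every very free family $\mathcal K$ of class $\beta$ has a very free factor with $\kappa\le4$ and degree at most $B_2$.*

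**Proof.** Consider the very free factors whose class $\gamma$ satisfies $\kappa(\gamma)\le4$ and $\beta\cdot\gamma\le\varepsilon\beta^2$. By (1), $\beta$ has large degree on every ruling. So Lemma 9 shows that such factors exist. Choose one, $\mathcal G$, with minimal degree, and subject to this with minimal $\sum i\,(\gamma\cdot E_i)$.

The class $\gamma$ is reduced. For suppose $\gamma\cdot\alpha_i<0$. Then a general member of $\mathcal G$ breaks on the wall of $\alpha_i$, and $(\beta-\gamma)\cdot\alpha_i>0$. Proposition 3 gives a factor of class $\gamma-m\alpha_i$, contrary to minimality.

Since $\gamma$ is reduced, its first eight multiplicities sum to at most $\frac83\deg\gamma$. So either $\deg\gamma$ is bounded or $\gamma\cdot E_9>8$. Assume the latter. By (2), $\gamma\cdot R>8$ for every irreducible rational curve $R$ other than $E_{10},\dots,E_r$.

We now apply Proposition 4 eight times. At each step the second factor has class $\gamma+\tau$, where $\tau$ is a sum of at most eight rigid curves. It therefore still meets every rigid curve other than $E_{10},\dots,E_r$. By Lemmas 3 and 4, a marking in which $\beta-\gamma-\tau$ is reduced has $H\cdot H'\le C$. So, inductively, $\|\tau\|$ is bounded.

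We obtain a very free factor of class $\gamma+\tau$ with $\kappa\ge11$. By Lemma 9 it has a decomposition containing three very free families with $\kappa\le4$. The class $\gamma'$ of one of the three satisfies both
$$\deg\gamma'\le\tfrac12\deg(\gamma+\tau),\qquad\beta\cdot\gamma'\le\tfrac12\beta\cdot(\gamma+\tau).$$
By Lemma 4, $\beta\cdot\tau\le\varepsilon\beta^2$ when $\kappa(\beta)$ is large. So $\beta\cdot\gamma'\le\varepsilon\beta^2$, and minimality gives $\deg\gamma\le\deg\tau$. $\square$

**Proposition 6.** *For every $n$ there is $k_n$, depending on $n$ and $r$, with the following property. If $\beta$ is reduced and $k_n\le\kappa(\beta)<2\beta\cdot\omega_1$, then every very free family of class $\beta$ has the factor $\mathcal L^n$.*

**Proof.** The upper bound on $\kappa(\beta)$ gives $m_3+\dots+m_r>d$. Hence $m_3>d/r$ and $\beta\cdot\omega_1>2d/r$.

Let $\mathcal H$ be very free of class $\beta-\lambda$, where $\|\lambda\|$ is bounded in terms of $n$ and $r$. For large $\kappa(\beta)$ we have:

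* (i) $[\mathcal H]$ meets every rigid curve of positive bounded degree, by (2).
* (ii) $\mathcal H$ has a very free factor with $\kappa\le4$ and degree at most an integer $B$ depending only on $r$.

For (ii), Lemma 3 shows that a marking in which $\beta-\lambda$ is reduced has $H\cdot H'\le C$. By (1), the hypothesis of Proposition 5 holds in that marking. All classes and curves used below will be bounded as required in (i) and (ii).

It suffices to find the factor $\mathcal L$ in a very free family $\mathcal K_0$ of class $\beta-jH$ with $j<n$. Put $s=7B$. Choose successively $\mathcal K_{i-1}=\mathcal K_i\mathcal F_i$ for $1\le i\le s$, with $\mathcal K_i$ very free and $\mathcal F_i$ a piece of least possible slope $\rho_i$. Then $\rho_1\le\dots\le\rho_s\le B$, and no birational factor of $\mathcal K_{i-1}$ has slope less than $\rho_i$.

A piece has slope at least $1/3$, with equality only for $\mathcal L$. So suppose $\rho_1>1/3$.

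The family $\mathcal K_{i-1}$ has no very free factor with $\kappa\le4$ and slope $\rho_i$. For otherwise break it by Lemma 6(b), and pass $C'$ to the complementary factor. If $C'$ is rigid it has positive degree, so (i) allows this. We are left with a factor of smaller slope.

Consequently all $\mathcal F_i$ have $\kappa=2$, and two of them with the same slope are the same ruling. Group the indices into blocks of equal slope. Consider a block of length $l\ge2$, beginning at $i$, with ruling $F$.

The class $\alpha=H+\rho_iK_X$ is orthogonal to $F$. Choosing one component $e'_a$ of each reducible fibre suitably, we can write
$$\alpha=tF+\sum c_ae'_a,\qquad c_a=-\alpha\cdot e_a'\in\tfrac12\mathbb Z_{\ge0}.$$
Here $t<0$, since $\alpha\cdot H<0$.

Let $\gamma$ be the class of the first piece after the block. If this is the last block, let $\gamma$ instead be the class of a factor of $\mathcal K_s$ given by (ii). In both cases $F\cdot\gamma>0$.

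As long as $\alpha\cdot\gamma\ge0$, some $a$ has $c_a>0$ and $\gamma\cdot e_a'>0$. The other component $e_a$ of that fibre has $\alpha\cdot e_a>0$, hence positive degree. By (i) and Lemma 8, we may use one copy of the ruling to replace $\gamma$ by $\gamma+e'_a$. This lowers $\alpha\cdot\gamma$ by at least $1/2$.

We can never reach $\alpha\cdot\gamma<0$, since that would give a factor of slope less than $\rho_i$. Thus $l\le2\alpha\cdot\gamma$ for the initial $\gamma$.

So a block followed by slope $\rho'$ has length at most $4(\rho'-\rho_i)$, and the last block has length at most $2B$. These bounds also hold for blocks of length one. They give $s\le6B$, a contradiction. $\square$

## 7. Irreducibility of $M^{\rm bir}_{0,n}(X,\beta)$

We argue by induction on the degree. To keep $\kappa$ constant during the induction, we pass degree to an auxiliary factor.

**Lemma 10.** *Let $\mathcal K_1,\mathcal K_2$ be very free families of the same class $\beta$, and let $\mathcal G$ be very free. If $\kappa(\beta)\ge k_4$ and $\kappa(\mathcal G)\ge k_4$, then $\mathcal K_1\mathcal G=\mathcal K_2\mathcal G$.*

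**Proof.** Take a marking in which $\beta$ is reduced, and use induction on its degree, for all $\mathcal G$ at once. By Lemma 1 we may assume that $m_9\ge1$ and $\kappa(\beta)<2\beta\cdot\omega_1$.

On the wall $p_1+\dots+p_9=0$, the pencil $|\omega_9|$ contains a null curve. Attach it to a general line. At the resulting stable map, the moduli space over $\Delta$ has dimension at least three, while its special fibre has dimension two. So this map is the limit of a curve on $X$. That curve is irreducible, birational and free, and it breaks. Let $\mathcal Q$ be its family, of class $H+\omega_9$.

We claim that $\mathcal Q$ is a factor of each $\mathcal K_i$. A free curve with a $(-1)$-curve attached is unobstructed. So we may attach $E_1,\dots,E_9$ to $\mathcal Q$ one at a time, smoothing at each step. The result has class $4H$, hence equals $\mathcal L^4$. By Proposition 6, $\mathcal K_i=\mathcal H_i\mathcal L^4$. Since $[\mathcal H_i]\cdot E_j=m_j\ge1$ for $j\le9$, the nine tails can be moved to $\mathcal H_i$ in the reverse order. Thus $\mathcal K_i=\mathcal H_i'\mathcal Q$.

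Next we claim that $\omega_9$ is open for $\mathcal G$ or for a very free factor of $\mathcal G$. Suppose it is not open for $g=[\mathcal G]$. Then $g-j\omega_9$ is nef for some $j\ge g\cdot\omega_9\ge\kappa(g)$. So $F\cdot g\ge2\kappa(g)$ for every ruling $F$. Proposition 6, in a marking in which $g$ is reduced, gives a factor of class $H'$. For $j\ge1$ the class $H'-j\omega_9$ has negative square, so $\omega_9$ is open for $H'$.

Proposition 3 now gives $\mathcal Q\mathcal G=\mathcal Q'\mathcal G'$, where $\mathcal Q',\mathcal G'$ are very free and $[\mathcal Q']=[\mathcal Q]-m\omega_9$ with $m\ge1$. Therefore
$$\mathcal K_i\mathcal G=(\mathcal H_i'\mathcal Q')\,\mathcal G'\qquad(i=1,2).$$
Both families $\mathcal H_i'\mathcal Q'$ have class $\beta-m\omega_9$, of smaller degree. The values of $\kappa$ are unchanged, so the induction hypothesis applies. $\square$

**Theorem 1.** *For every $r$ there is a constant $k(r)$ with the following property. Let $X$ be the blow-up of $\mathbb P^2$ at $r$ very general points, and let $\beta$ be a class with $-K_X\cdot\beta\ge k(r)$. Then $M^{\rm bir}_{0,n}(X,\beta)$ is irreducible or empty for every $n\geq0$.*

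**Proof.** We may assume $n=0$, and $r\ge9$ by adding points of multiplicity zero. Choose $s$ with $3s\ge k_4$, and put $k(r)=\max(k_s,\,k_4+3s)$.

First let the points be generic on the cubic. Let $\mathcal K_1,\mathcal K_2$ be birational families of class $\beta$, which we may take to be reduced. Either Lemma 1 applies, or Proposition 6 gives $\mathcal K_i=\mathcal K_i'\mathcal L^s$. In the second case Lemma 10, with $\mathcal G=\mathcal L^s$, shows that $\mathcal K_1=\mathcal K_2$.

Now specialize very general points to such a configuration. The limit of a birational family contains cycles depending on $\kappa(\beta)-1$ parameters. By (D2), it contains the general member of the unique birational family on the special surface. This member is free, so the relative moduli space is smooth there. Hence only one family can specialize to it. $\square$

**Corollary 1.** *Let $m_1,\dots,m_r\ge3$ and $\sum m_i\le3d-k(r)$. The irreducible rational plane curves of degree $d$, with ordinary points of multiplicities $m_1,\dots,m_r$ and otherwise only nodes, form an irreducible or empty family.*

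**Proof.** Order the multiple points. The normalization of such a curve is an immersion. Its normal bundle, twisted down by the $\sum m_i$ preimages of the multiple points, has degree $3d-\sum m_i-2\ge0$. So the family maps smoothly to $(\mathbb P^2)^r$, and every component dominates. A very general fibre is open in $M^{\rm bir}_{0,0}(X,\beta)$, and Theorem 1 applies. $\square$
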